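\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title[Blow-up for the Maxwell-Schr\"odinger system]{Finite time blow-up for the defocusing non-linear Maxwell-Schr\"odinger system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Maxwell-Schr\"odinger system on $\R^3$, with a defocusing power non-linearity of any sufficiently large degree, has solutions which blow up in finite time. The initial data are smooth, compactly supported and of arbitrarily small energy. The same result holds for the defocusing non-linear Schr\"odinger equation on $\R^3$, for which blow-up was known only in dimension at least five.

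The singularity is self-similar. Its profile is found in the limit of infinite power, where it describes a flow that nearly touches the speed of sound on one sphere. The small wave reflected there is tuned, by a degree argument, so that the profile is regular at the origin.
\end{abstract}
\maketitle

\section{Introduction}
We consider the non-linear Maxwell-Schr\"odinger system in the Coulomb gauge,
\begin{equation}\label{MS}
\begin{cases}
i\partial_tu=-\Delta_Au+\phi u+|u|^{\gamma-1}u\\
\square A=\mathbb PJ
\end{cases}\qquad t\in\R,\ x\in\R^3.
\end{equation}
Here $\operatorname{div}A=0$, $\Delta_A=(\nabla-iA)^2$, $\phi=(-\Delta)^{-1}|u|^2$, $J=2\IM(\bar u(\nabla-iA)u)$, and $\mathbb P$ is the Leray projection. The system models a quantum plasma, whose pressure is represented by the power term. It conserves the charge $\|u\|_{L^2}^2$ and the energy
\[
\int_{\R^3}|(\nabla-iA)u|^2+\frac12\big(|\partial_tA|^2+|\nabla A|^2+|\nabla\phi|^2\big)+\frac2{\gamma+1}|u|^{\gamma+1}\,dx.
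\]

Every term of the energy is non-negative, and the basic question is whether this prevents singularities. Without the power term it does, as shown by Nakamura and Wada \cite{NW} for regular solutions and by Bejenaru and Tataru \cite{BT} in the energy space. For \eqref{MS}, after the local theory of \cite{ADM}, Antonelli, Marcati and Scandone \cite[Theorem 4.1]{AMS} proved that for every $\gamma>1$ each datum $(u_0,A_0,A_1)\in H^2\times H^2\times H^1$, with $A_0,A_1$ divergence free, has a unique maximal solution continuous in that space. They also showed that this solution is global if $\gamma\le3$. We prove that global existence fails for large $\gamma$.

The question already arises for the defocusing Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu=-\Delta u+|u|^{\gamma-1}u.
\end{equation}
On $\R^3$ its regular solutions are global for $\gamma\le5$, see \cite{Caz,CKSTT}. Global regularity in the energy-supercritical range is one of the problems raised by Bourgain \cite{Bo}. Tao \cite{Tao} obtained blow-up for systems with specially designed non-linearities. For \eqref{NLS} itself, blow-up was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, for certain powers in certain dimensions $d\ge5$; non-radial examples are given in \cite{CGSS}. These works rely on smooth implosions of a compressible fluid, which are fast enough only if $d\ge5$. A recent preprint of OpenAI \cite{OAI} obtains stable self-similar blow-up on the twelve-dimensional torus for a large odd power. To our knowledge, no blow-up from smooth data was known for \eqref{MS}, or for \eqref{NLS} in dimension three.

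Throughout the paper $a:=1/(\gamma-1)$. Our main result is the following.

\begin{theorem}\label{th:main}
There is $\gamma_0>5$ with the following property. For every real $\gamma\ge\gamma_0$ there exist radial data $u_0\in C_c^\infty(\R^3)$, of arbitrarily small charge and energy, such that the maximal solution to \eqref{MS} with data $(u_0,0,0)$ has a finite lifespan $T$. Moreover $A\equiv0$ and
\begin{equation}\label{asym}
\big\|(T-t)^{a(1+i\beta)}u(t,\sqrt{T-t}\;\cdot\,)-Q\big\|_{L^\infty}\le C(T-t)^\kappa
\end{equation}
for some $\kappa>0$, with $\beta$ and $Q$ as in Theorem \ref{th:profile}. In particular $|u(t,0)|\to\infty$ as $t\uparrow T$. If $\gamma$ is an odd integer, $u$ is smooth on $[0,T)\times\R^3$.

The same statement holds for the equation \eqref{NLS} on $\R^3$.
\end{theorem}

Most of the work goes into the construction of the profile.

\begin{theorem}\label{th:profile}
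There are $\gamma_1,C_*>0$ such that, for every $\gamma\ge\gamma_1$, there exist $\beta>0$ and a smooth, radial, nowhere vanishing solution to
\begin{equation}\label{profile}
\Delta Q+\tfrac i2\,y\cdot\nabla Q+a(i-\beta)Q=|Q|^{\gamma-1}Q,\qquad y\in\R^3,
\end{equation}
with $\gamma|Q|^{\gamma-1}\le C_*$ and $|\nabla^lQ(y)|\le C_{l,\gamma}\langle y\rangle^{-2a-l}$ for all $l\ge0$.
\end{theorem}

Our proof gives no explicit value of $\gamma_0$. It says nothing about $5<\gamma<\gamma_0$, nor about the stability of the blow-up.

Let us describe the construction. A generic solution to \eqref{profile} has a tail oscillating like $e^{-i|y|^2/4}$, which is incompatible with smooth data and must be removed. We write $Q=a^ae^{a\psi}$, let $a\to0$, and then take $\beta$ large. At the scale $|y|^2\approx\beta$ the equation becomes that of a self-similar fluid flow, with a sonic saddle point. We follow the supersonic trajectories that pass at a small distance $\delta$ from the saddle. The exact solution with no oscillation at infinity acquires a small oscillation in this passage, which then grows toward the origin. Regularity at the origin requires an oscillation of a prescribed size and phase. We adjust the size with $\delta$ and the phase with $\beta$.

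The idea of seeking exactly self-similar solutions at a large power comes from \cite{OAI}. The use of the fluid limit comes from \cite{MRRS}, and the collapsing cavities of Hunter \cite{Hu} suggested looking for a profile depleted at the center. We select non-oscillating solutions by integrating along complex paths, which is classical \cite{Wa}, and we measure their mismatch in the spirit of \cite{KS}. The passage from the profile to smooth data follows a familiar scheme, compare \cite{MRRS,DS}.

Section 2 reduces \eqref{profile} to a slow-fast system and studies its slow part. In Section 3 we construct non-oscillating solutions on the two sides of the saddle, and show that they do not match. Section 4 contains the estimates between the saddle and the origin. Theorems \ref{th:profile} and \ref{th:main} are proved in Sections 5 and 6.

\section{Notation and preliminaries}
We write $f\lesssim g$ if $f\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$. In Sections 2--5 the constants do not depend on the parameters $\beta,\delta$, and $o(1)$ refers to $\beta\to\infty$.

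We use three standard facts. By the Poincar\'e-Miranda theorem, a continuous map from a box in $\R^n$ to $\R^n$ has a zero if, for each $l$, its $l$-th component has opposite signs on the $l$-th pair of faces. On a rectangle with sides at least $\frac12$, the Landau-Kolmogorov inequality reads
\begin{equation}\label{LK}
\|\nabla F\|_\infty\le C_N\big(\|F\|_\infty+\|F\|_\infty^{1-1/N}\|\nabla^NF\|_\infty^{1/N}\big).
\end{equation}
The third fact is the structure theorem for quasi-compact semigroups \cite[Section V.3]{EN}. It also holds in real spaces, by complexification.

\begin{lemma}\label{le:qc}
Let $\mathcal L$ be a compact perturbation of the generator of an exponentially decaying $C_0$-semigroup on a Hilbert space. There are $\kappa>0$ and a finite rank projection $\Pi$, commuting with $e^{s\mathcal L}$, such that $\|e^{s\mathcal L}(1-\Pi)\|\lesssim e^{-2\kappa s}$ and the eigenvalues of $\mathcal L$ on the range of $\Pi$ have non-negative real part.
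\end{lemma}

Set $\xi=|y|^2/4$, $Q=a^ae^{a\psi(\xi)}$, $\alpha=\RE\psi$ and $\chi=\psi_\xi$. Then $|Q|^{\gamma-1}=ae^\alpha$, and \eqref{profile} becomes
\begin{equation}\label{ode}
\xi\chi_\xi+\big(\tfrac32+i\xi\big)\chi+a\xi\chi^2=e^\alpha+\beta-i,\qquad\alpha_\xi=\RE\chi.
\end{equation}
Until Section 5 we take $a=0$. In terms of $Z:=\xi^{3/2}\chi$ the equation is
\begin{equation}\label{Z}
Z_\xi+iZ=\xi^{1/2}(e^\alpha+\beta-i),\qquad\alpha_\xi=\xi^{-3/2}\RE Z.
\end{equation}
Let $h=1/\beta$ and $X=h\xi$; primes denote derivatives in $X$. Introduce real unknowns $\eta,j$ by
\begin{equation}\label{subst}
\alpha=\eta+\log\xi,\qquad Z=\xi^{3/2}\big(h\eta'+i(j-\eta)\big)+\xi^{1/2}(1-i\beta)+\tfrac i2\xi^{-1/2}.
\end{equation}
Taking real and imaginary parts, we find that \eqref{Z} is equivalent to
\begin{equation}\label{sys}
h^2\Big(\eta''+\frac3{2X}\eta'\Big)+\eta-e^\eta=j,\qquad Xj'=\frac32(\eta-j)-2+\frac1{2X}+\frac{h^2}{4X^2}.
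\end{equation}

Near the origin, the solution will be governed by the function
\[
G(\xi):=\int_0^1\sqrt{1-t}\;\frac{\sin\xi t}t\,dt.
\]
We need the absence of the Gibbs phenomenon for means of order $\frac12$, which is classical \cite{Gr}. We include a proof.

\begin{lemma}\label{le:gibbs}
For large $\xi_1$ and $0\le\xi\le\xi_1$ we have $G(\xi)\le G(\xi_1)+C\xi_1^{-3/2}$.
\end{lemma}

\begin{proof}
In $\int\sqrt{1-t}\,e^{i\xi t}dt/t$, deform $[0,1]$ into a small quarter circle around $0$ and the half-lines $i\R_+$ and $1+i\R_+$. This gives
\[
\Big|G(\xi)-\frac\pi2+\int_0^\infty\frac{e^{-\xi t}\,dt}{2\RE\sqrt{1+it}}\Big|\le\frac{\sqrt\pi}2\,\xi^{-3/2}.
\]
Since $1\le\RE\sqrt{1+it}\le1+t^2/8$, the integral lies between $\frac1{2\xi}-\frac1{8\xi^3}$ and $\frac1{2\xi}$. Hence $G=\frac\pi2-\frac1{2\xi}+O(\xi^{-3/2})$, and it suffices to show that $G<\frac\pi2$ everywhere. For $\xi\ge3.4$ this follows from $\sqrt\xi\,(1-\frac1{4\xi^2})>1.8>\sqrt\pi$. For $\xi\le3.4$, the bound $\sin t\le t-t^3/6+t^5/120$ gives
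\[
G(\xi)\le\tfrac23\xi-\tfrac8{315}\xi^3+\tfrac{32}{51975}\xi^5.
\]
This polynomial is increasing, and its value at $3.4$ is less than $1.55$.
\end{proof}

For $h=0$, system \eqref{sys} reduces to $j=\eta-e^\eta$ and
\begin{equation}\label{slow}
\eta'=\Psi(X,\eta):=\frac{1-X}{2X^2(1-e^\eta)}-\frac3{2X}.
\end{equation}
The point $(X,\eta)=(1,0)$ is the sonic saddle. For small $\delta>0$, let $\eta_\delta$ be the solution with $\eta_\delta(1)=-\delta$, and set
\begin{gather*}
z=e^{\eta_\delta},\quad j_\delta=\eta_\delta-z,\quad\omega=\sqrt{1-z},\quad\lambda=\frac{3z}{2X\omega^2},\quad\Lambda=\exp\int_1^X\lambda,\\
\varrho=\min\{1,\delta+|X-1|\},\qquad d=|X|\varrho,\qquad m_\pm=\frac{\sqrt{17}\pm3}4,\qquad\mu_\pm=\frac3{2m_\pm}.
\end{gather*}
Note that $m_\pm=\frac1{2m_\pm}\pm\frac32$, that $\mu_+<1$, and that $5<\mu_-<\frac{11}2$.

\begin{lemma}\label{le:slow}
\textup{(i)} The function $\eta_\delta$ exists and is negative on $(0,\infty)$. It converges as $\delta\to0$ to a function $\eta_0$, and $|\eta_\delta-\eta_0|\le\delta$. We have $\omega^2\approx\varrho$ and
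\begin{gather}
\omega^2=m_\pm|X-1|+O(\delta+|X-1|^2)\quad\text{if }0\le\pm(X-1)\le\tfrac12,\label{corner}\\
(1-X)\omega'/\omega\le9/16.\label{916}
\end{gather}
Moreover $\eta_\delta=-2\log X+O(1)$ for $X\ge1$, and $\eta_\delta=-\frac1{2X}+O(\log\frac2X)$ for $X\le1$.

\textup{(ii)} For a small $c>0$, $\eta_{\delta'}(X)$ is holomorphic in the region $|\delta'-\delta|\le c\delta$, $\RE X>0$, $|\IM X|\le c\,d(\RE X)$. There $|\omega|^2\approx\varrho$, $|z|\lesssim\min\{|X|^2,|X|^{-2}\}$, and for $l=1,2$
\[
|\partial_X^l\omega|\lesssim|\omega|d^{-l},\qquad|\partial_X^l\eta_{\delta'}|\lesssim\varrho\,d^{-l}(1+|X|^{-1}).
\]
Finally $|\Lambda|\approx(\varrho/\delta)^{\pm\mu_\pm}$ if $\pm(\RE X-1)\ge0$.
\end{lemma}

\begin{proof}
(i) The derivative $\partial_\eta\Psi=\frac{1-X}{2X^2}\frac z{(1-z)^2}$ has the sign of $1-X$. Hence the distance between two solutions decreases as $X$ moves away from $1$. Moreover $\Psi<0$ for $X\ge1$, while $\Psi>0$ if $X<1$ and $\omega^2<\frac{1-X}{3X}$. Thus $\eta_\delta$ exists globally and stays negative, and $\eta_0$ exists.

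For large $C$, the functions
\[
-m_\pm|X-1|+C|X-1|^2\quad\text{and}\quad-\delta-m_\pm|X-1|-C|X-1|^2
\]
are upper and lower barriers near $X=1$, on the side $\pm(X-1)>0$. This gives \eqref{corner}. It also shows that $\Psi$ is bounded near $X=1$, and together with the sign conditions above it gives $\omega^2\approx\varrho$. For \eqref{916}, set $t=(1-X)/(X\omega^2)$; then \eqref{slow} gives $(1-X)\omega'/\omega=\frac z4t(3-t)$.

For $X\ge2$ we have $\Psi\le-\frac3{2X}$ and $\Psi=-\frac2X+O(X^{-2}+z/X)$. For $X\le\frac12$ we have $\Psi\ge\frac1{2X^2}-\frac2X$ and $\Psi=\frac1{2X^2}+O(X^{-1}+z/X^2)$. The asymptotics follow.

(ii) If $X$ is real and $|\eta-\eta_\delta|\le2c\delta$, then $\RE\partial_\eta\Psi$ still has the sign of $1-X$. Hence $|\eta_{\delta'}-\eta_\delta|\le|\delta'-\delta|$ on the real axis. Next integrate \eqref{slow} along vertical segments of length $c\,d$. If $\RE X$ is bounded below, $\eta$ changes by $O(c\varrho)$. If $\RE X$ is small, it changes by $O(c/|X|)$, so that $\RE\eta\le-1/(4|X|)$. The bounds on $\omega$ and $z$ follow, and the derivatives are bounded by \eqref{slow} and Cauchy's estimates, after decreasing $c$.

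By \eqref{corner}, $\lambda=\mu_\pm/\varrho+O(1+\delta/\varrho^2)$ for real $X$ near $1$, and the error is integrable uniformly in $\delta$. Away from $1$, $\lambda$ is integrable. Along vertical segments $|\lambda|d\lesssim1$. This proves the estimate of $\Lambda$.
\end{proof}

\section{Non-oscillating solutions}
We set
\[
\eps=h\delta^{-3/2},\qquad X_1=\beta^{-1/10},\qquad\eps_X=\frac h{|\omega|d},\qquad w=\delta\min\{|X|,|X|^{-1}\}.
\]
We call $(\delta,\beta)$ \emph{admissible} if $\delta\le2\beta^{-1/10}$ and $\eps\le\eps_0$, where $\eps_0$ is a small constant. Considering separately $X$ small, $X$ close to $1$ and $X$ large, one checks that
\begin{equation}\label{small}
\eps_X\lesssim\eps,\qquad h^2d^{-2}(1+|X|^{-1})\lesssim\eps w\qquad\text{for }|X|\ge X_1/2.
\end{equation}

Fix small constants $\vartheta\ll X_0\ll1$. Let $b_+(t)=t-1+\vartheta\delta$ on $[1-\vartheta\delta,\infty)$. Let $b_-$ be the continuous function on $[X_1/2,1+\vartheta\delta]$ which equals $t$ for $t\le X_0$, is affine for $t\ge X_0$, and vanishes at $1+\vartheta\delta$. Define
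\[
\Omega_\pm=\{X\in\mathbb C:\ |\IM X|\le\vartheta b_\pm(\RE X)\}.
\]
Each real $X\ge1$, respectively $X\in[X_1,1]$, is the center of a disc of radius $\approx d$ contained in $\Omega_+$, respectively $\Omega_-$.

\begin{proposition}\label{pr:slow}
For admissible $(\delta,\beta)$, system \eqref{sys} has solutions $(\eta^\pm,j^\pm)$, holomorphic in $\Omega_\pm$ and real on the real axis, such that $j^\pm(1)=j_\delta(1)$ and
\begin{equation}\label{close}
|\eta^\pm-\eta_\delta|\lesssim\eps\delta,\qquad|j^\pm-j_\delta|\lesssim\eps\delta\varrho.
\end{equation}
They extend holomorphically, with the same bounds, to complex parameters $(\delta',h')$ with $|\delta'/\delta-1|+|h'/h-1|\le\vartheta^2$.
\end{proposition}

\begin{proof}
We allow complex parameters from the start. The domains and weights are those of the real ones.

\emph{Step 1: paths.} By \eqref{916}, and since $X\omega'$ is small near $X=0$, we have $(b_+\omega)'\gtrsim\omega$. Similarly $(b_-\omega)'\gtrsim\omega$ to the left of $X_0$, and $-(b_-\omega)'\gtrsim\omega$ to its right. On the upper boundary $X=t+i\vartheta b(t)$, Taylor's formula gives
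\[
\IM(\omega\,dX)=\big(\vartheta(b\omega)'+O(\vartheta^2\omega)\big)dt,
\]
and complex parameters only affect the error term. Let $\Gamma_2(X)$ be the path that rises vertically from $X$ to the upper boundary and then follows it, to infinity in $\Omega_+$, or to the vertex $X_0(1+i\vartheta)$ in $\Omega_-$. Let $\Gamma_1(X)$ be the analogous downward path. Then
\begin{equation}\label{prog}
\mp\IM(\omega\,dX/h)\gtrsim|\omega\,dX/h|\qquad\text{along }\Gamma_{1,2}.
\end{equation}

\emph{Step 2: integral equations.} Write $\eta=\eta_\delta+D$, $j=j_\delta+S$ and $D=S/\omega^2+E$. The second equation in \eqref{sys}, with $S(1)=0$, becomes
\begin{equation}\label{Seq}
S=\Lambda\int_1^X\Lambda^{-1}\Big(\frac{3E}{2X'}+\frac{h^2}{4X'^3}\Big)dX'.
\end{equation}
With $V_{1,2}=hE'/\omega\pm iE$ and $\mathcal D=\partial_X^2+\frac3{2X}\partial_X$, the first one becomes $hV_{1,2}'\mp i\omega V_{1,2}=\mathcal G$, where
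\[
\omega\mathcal G=z(e^D-1-D)-h^2\mathcal D\Big(\eta_\delta+\frac S{\omega^2}\Big)-h^2\Big(\frac3{2X}+\frac{\omega'}\omega\Big)E'.
\]
We regard $\mathcal G$ as a function of $V=(V_1,V_2)$, through \eqref{Seq} and the relations $2iE=V_1-V_2$, $2hE'=\omega(V_1+V_2)$. We solve
\begin{equation}\label{Veq}
V_{1,2}(X)=-\frac1h\int_{\Gamma_{1,2}(X)}\exp\Big(\mp\frac ih\int_X^{X'}\omega\Big)\mathcal G(X')\,dX'.
\end{equation}
The two relations are consistent for any solution, as one sees by subtracting the equations for $V_1$ and $V_2$.

\emph{Step 3: contraction.} We work with holomorphic $V$ and the norm $\sup|V|/w$. Suppose this norm is at most $M\le1$, and let $M'=M+\eps$. In \eqref{Seq} we integrate along the real axis and then vertically. Lemma \ref{le:slow}, the inequality $\mu_+<1$ and \eqref{small} give $|S|\lesssim M'\delta\varrho$. Differentiating \eqref{Seq}, we also obtain
\[
|D|\lesssim M'\delta,\qquad|\mathcal D(S/\omega^2)|\lesssim M'\delta d^{-2}+|E'|/d.
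\]
Now $h^2|E'|/d\lesssim\eps_XM\varrho w$ and $|z|\delta^2\lesssim\varrho w$. Using \eqref{small} for the remaining terms, we get
\[
|\mathcal G|\lesssim(\eps+M^2)|\omega|w.
\]
In the same way, the Lipschitz constant of $V\mapsto\mathcal G/\omega$ is $O(\eps+M)$.

By \eqref{prog}, the kernel in \eqref{Veq} decays at the rate $|\omega/h|$, while $\log w$ varies at the rate $1/|X|\lesssim\eps|\omega/h|$. Hence the norm of the right-hand side of \eqref{Veq} is $\lesssim\sup|\mathcal G|/|\omega w|$. It is holomorphic by Cauchy's theorem. So \eqref{Veq} has a unique solution in a small ball, and its norm is $O(\eps)$. This gives \eqref{close}.

The solution is real for real parameters, by uniqueness. It is holomorphic in the parameters, since the iterates are. Finally, the endpoints of the paths do not depend on the parameters. By uniqueness on the intersection of two domains, the solutions attached to nearby real parameters are therefore continuations of one another.
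\end{proof}

We measure the mismatch of the two solutions by
\[
\mathcal R(\delta,\beta):=\delta^{-1}\Big[(\eta^+-\eta^-)+ih\delta^{-1/2}(\eta^+-\eta^-)'\Big]_{X=1}.
\]
By Cauchy's estimates, for every $N\ge0$,
\begin{equation}\label{Rsmooth}
|\nabla^N_{\log\delta,\log\beta}\mathcal R|\le C_N\,\eps.
\end{equation}
The mismatch does not vanish identically in the limit $\delta\to0$.

\begin{proposition}\label{pr:nonzero}
However small $\eps_0$ is, there is $\eps_1\in(0,\eps_0)$ such that
\[
\limsup_{\delta\to0}|\mathcal R(\delta,\eps_1^{-1}\delta^{-3/2})|>0.
\]
\end{proposition}

\begin{proof}
Suppose that $\mathcal R\to0$ as $\delta\to0$, for every fixed $\eps\in(0,\eps_0)$.

\emph{Step 1: the limit equation.} Set $X=1+\delta\sigma$, $\eta=\delta f$ and $j=-1+\delta^2I$. Then $\eta_\delta/\delta$ converges to the solution $Y$ of
\[
\frac{dY}{d\sigma}=\frac\sigma{2Y}-\frac32,\qquad Y(0)=-1.
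\]
By \eqref{close} and Montel's theorem, along a sequence $\delta\to0$ the rescaled solutions $(\eta^\pm,j^\pm)$ converge, locally uniformly in $(\sigma,\eps)$. The limits are holomorphic in sectors around the two real half-axes, and solve
\[
\eps^2f_{\sigma\sigma}=\tfrac12f^2+I,\qquad I_\sigma=\tfrac32f-\tfrac\sigma2.
\]
By our assumption they have the same Cauchy data at $\sigma=0$.

Let $K=\eps^{-2/3}$, $f^K(s)=Kf(s/K)$ and $I^K(s)=K^2I(s/K)$. We obtain a continuous family of solutions on the whole real line to
\begin{equation}\label{lim}
f_{ss}=\tfrac12f^2+I,\qquad I_s=\tfrac32f-\tfrac s2,
\end{equation}
defined for all large $K$. In both sectors they satisfy
\begin{equation}\label{fK}
|f^K-KY(s/K)|\lesssim\eps K,\qquad|I^K+\tfrac12K^2Y(s/K)^2|\lesssim\eps K(K+|s|).
\end{equation}
On the real axis, $KY(s/K)$ is strictly decreasing in $K$, and it is less than $-m_\pm|s|$ for $\pm s>0$, because solutions to the equation for $Y$ do not cross. Moreover $Y\pm m_\pm\sigma$ is bounded in the sector around $\R_\pm$. This holds on the real axis by \eqref{corner}, and extends along vertical segments, since the derivative of this function is $O(1/|\sigma|)$ times the function itself.

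\emph{Step 2: two analytic curves of solutions.} System \eqref{lim} has the exact solutions $f=\mp m_\pm s$, $I=-\frac12m_\pm^2s^2$. With $\omega^2=\pm m_\pm s$, a perturbation $(D,S)$ of one of them solves
\[
D_{ss}+\omega^2D=S+\tfrac12D^2,\qquad S_s=\tfrac32D.
\]
Consider this system on a narrow sector around $\R_\pm$ with vertex $\pm R$, where $R$ is large, and prescribe $S(\pm R)=c$. The proof of Proposition \ref{pr:slow} applies with
\[
h=1,\quad\delta=w=R,\quad\varrho=d=|s|,\quad\Lambda=(\pm s/R)^{\pm\mu_\pm},\quad\eps=R^{-3/2}.
\]
There is now no source term, the term $c\Lambda$ is added to \eqref{Seq}, and $M'=M+|c|/R^2$.

We obtain $c_0>0$, independent of $R$, and solutions $f_c^\pm$ for $|c|\le c_0R^2$. They are analytic in $c$, negative on the half-line $\pm s\ge R$, and $f_0^\pm=\mp m_\pm s$. Conversely, any holomorphic solution in the sector for which $|D|+|D_s/\omega|+|S/s|$ is at most a small multiple of $R$ satisfies the integral equations. So it is one of the $f_c^\pm$.

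Take $R=LK_1$, with $L$ large and then $K_1$ large. By \eqref{fK} and Cauchy's estimates, for $K\in[K_1/2,K_1]$ we have $f^K=f^+_{c(K)}=f^-_{p(K)}$, with continuous functions $c$ and $p$. By \eqref{fK} and the properties of $Y$, both are negative, and
\begin{equation}\label{orient}
c(K_1)<c(K_1/2),\qquad p(K_1)<p(K_1/2).
\end{equation}

\emph{Step 3: continuation.} Let $[c(K_1),c_*)$ be the largest interval of negative values of $c$ on which $f_c^+$ extends to $\R$ and equals $f_p^-$ for some $p=p(c)\in[-c_0R^2,0)$. It contains $[c(K_1),c(K_1/2))$. The map $c\mapsto p(c)$ is continuous and injective, so it is increasing by \eqref{orient}. Let $p_*\le0$ be its limit at $c_*$.

These solutions have bounded Cauchy data at $s=\pm R$. Integrating \eqref{lim} over $[-R,R]$, and using $|I|\le C+C\|f\|_{L^1}$, we get $\|f\|_{L^2}^2\le C+C\|f\|_{L^2}$. Hence $I$ is bounded, $f_{ss}$ is bounded in $L^1$, and $f$ is bounded in $C^1([-R,R])$. Passing to the limit, $f^+_{c_*}$ extends to $\R$ and equals $f^-_{p_*}$.

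Since $f_0^+$ is positive for $s<0$ and $f_0^-$ is positive for $s>0$, we must have $c_*<0$ and $p_*<0$. For $c$ near $c_*$, the Cauchy data of $f_c^+$ at $-R$ are analytic in $c$, and their $I$-component determines an analytic function $p(c)$. The identity $f_c^+=f^-_{p(c)}$ holds for $c<c_*$, so by analyticity it holds beyond $c_*$. This contradicts the maximality of the interval.
\end{proof}

\section{A priori estimates}
We now continue $\eta^+$ to the left of $X=1$. Set
\[
\nu=\frac{\mu_-}2-\frac14\in\Big(2,\frac52\Big),\qquad F=\beta^{1/2}\delta^{1-\nu}\mathcal R,\qquad\Theta=\int_0^1\sqrt{1-e^{\eta_0}}\,dX>0.
\]
Let $\xi_1=\beta X_1=\beta^{9/10}$, and let $(\alpha^\pm,Z^\pm)$ correspond to $(\eta^\pm,j^\pm)$ through \eqref{subst}.

\begin{proposition}\label{pr:left}
Let $\eps_0$ be small enough. If $(\delta,\beta)$ is admissible, $\beta$ is large and $0<|F|\le\beta^{1/10}$, then $\eta^+$ extends to $[X_1,\infty)$. At $\xi=\xi_1$ we have
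\begin{gather}
\alpha^+=-\tfrac12\beta^{1/10}+O(\log\beta),\qquad Z^-=-i\beta\xi_1^{1/2}+o(\beta),\label{atxi1}\\
|Z^+-Z^-|\approx\beta|F|,\qquad\arg(Z^+-Z^-)=\arg F+\Theta\beta+O(\beta^{9/10}).\label{osc}
\end{gather}
The argument on the left depends continuously on the parameters whenever $\arg F$ does.
\end{proposition}

\begin{proof}
In this proof $z=e^{\eta^-}$, and $\omega,\lambda$ are defined in terms of this $z$. By \eqref{close}, Cauchy's estimates and the proof of Lemma \ref{le:slow}, on $[X_1,1]$ we have
\[
\omega^2\approx\varrho,\quad|z-e^{\eta_0}|\lesssim\delta,\quad|\omega'|d+|\omega''|d^2\lesssim\omega,\quad\exp\int_X^1\lambda\approx(\varrho/\delta)^{\mu_-}.
\]
Let $D=\eta^+-\eta^-$, $S=j^+-j^-$, and
\[
P=hD',\qquad W=D+\frac{iP}\omega,\qquad r=|W|,\qquad H=S+\frac{3hP}{2X\omega^2}.
\]
Then $S(1)=0$ and $|W(1)-\delta\mathcal R|\le\frac12\delta|\mathcal R|$. Set $N=z(e^D-1-D)$ and $g=\frac3{2X}(1+\omega^{-2})$. As long as $r\le1$, system \eqref{sys} gives
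\begin{equation}\label{PH}
hP'=-\omega^2D+N+H-hgP,\qquad H'=\lambda H+O\Big(\frac{r^2+\eps_X\varrho r}d\Big).
\end{equation}
Indeed $XS'=\frac32(D-S)$, and the terms linear in $D$ cancel in $H'$.

Since $g=3/X+\lambda$, the function
\[
\bar r(X):=r(1)\Big(\frac{\omega(1)}{\omega(X)}\exp\int_X^1g\Big)^{1/2}
\]
satisfies $\bar r\approx|F|\beta^{-1/2}\varrho^\nu X^{-3/2}$. Let $e_X=\eps_X+\bar r/\varrho$. Then
\begin{equation}\label{eX}
\frac{\bar r}\varrho\lesssim\beta^{-1/4},\qquad\sup e_X+\int_{X_1}^1e_X\frac{dX}d\lesssim\eps_0+\beta^{-1/4}.
\end{equation}

We prove that $\frac12\bar r\le r\le2\bar r$ by a continuity argument, starting from $X=1$. Assume that this holds on $[X,1]$. We have $\lambda\ge0$ and $|H(1)|\lesssim\eps\delta\,r(1)$. Moreover $e_X\varrho\bar r$ is comparable to a sum of two terms, each a product of positive powers of $\varrho$ and $1/X$. Integrating the second equation in \eqref{PH} leftwards, we get
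\begin{equation}\label{H}
|H|+d|H'|\lesssim e_X\varrho\,r.
\end{equation}

Consider the modified energy
\[
\mathcal E=\frac{P^2+\omega^2D^2}2-z\Big(e^D-1-D-\frac{D^2}2\Big)-HD+\frac h2\Big(g+\frac{\omega'}\omega\Big)DP.
\]
By \eqref{H}, $\mathcal E=\frac12\omega^2r^2(1+O(e_X))$. By \eqref{PH} and \eqref{H}, the derivative of the sum of its first three terms is $-gP^2+\omega\omega'D^2+O(e_X\varrho r^2/d)$. Also
\[
(hDP)'=P^2-\omega^2D^2+O(e_X\varrho r^2),
\]
while $g+\omega'/\omega$ and its derivative are $O(d^{-1})$ and $O(d^{-2})$. Adding up,
\[
\mathcal E'=\Big(\frac{\omega'}\omega-g+O\Big(\frac{e_X}d\Big)\Big)\mathcal E.
\]
By \eqref{eX}, $r=\bar r\,(1+O(\eps_0+\beta^{-1/4}))$. This closes the continuity argument.

Next, \eqref{PH} and \eqref{H} give $hW'=-i\omega W+O(e_X\omega r)$. Hence
\[
\arg W(X_1)-\arg W(1)=\beta\int_{X_1}^1\omega\,dX+O(\beta^{3/4})=\Theta\beta+O(\beta^{9/10}).
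\]
In the last step we used $|\omega-\sqrt{1-e^{\eta_0}}|\lesssim\delta\varrho^{-1/2}$ and $\delta+X_1\lesssim\beta^{-1/10}$.

At $X_1$ we have $\omega=1+o(1)$ and $S=o(r)$. By \eqref{subst},
\[
Z^+-Z^-=\xi_1^{3/2}\big(P+i(S-D)\big)=-i\xi_1^{3/2}W(X_1)(1+o(1)).
\]
This proves \eqref{osc}. Finally, at $X_1$ we have $\eta^-=-\frac12\beta^{1/10}+O(\log\beta)$, $|(\eta^-)'|\lesssim X_1^{-2}$ and, by \eqref{sys}, $|j^--\eta^-|\lesssim h^2X_1^{-3}$. Inserting these bounds in \eqref{subst} gives \eqref{atxi1}.
\end{proof}

We turn to the solutions to \eqref{ode} that are regular at the origin. They are determined by $\alpha(0)$ through the Volterra system
\begin{equation}\label{volt}
Z=e^{-i\xi}\int_0^\xi t^{1/2}e^{it}\big(e^\alpha+\beta-i-at\chi^2\big)dt,\qquad\alpha=\alpha(0)+\int_0^\xi\RE\chi.
\end{equation}
This system is locally solvable for continuous $\chi$, with continuous dependence on $(\alpha(0),\beta,a)$. For $a=0$, if the term $e^\alpha$ is dropped, then
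\[
\chi=(\beta-i)\int_0^1\sqrt{1-t}\,e^{-i\xi t}dt.
\]
The corresponding increment $\ell(\xi):=\int_0^\xi\RE\chi$ equals $\beta G(\xi)+O(\log(2+\xi))$.

\begin{lemma}\label{le:inner}
In the setting of Proposition \ref{pr:left}, let $|\theta|\le1$. Let $(\alpha^0,Z^0)$ solve \eqref{volt} with $a=0$ and $\alpha^0(0)=\alpha^+(\xi_1)-\ell(\xi_1)+\theta$. This solution exists on $[0,\xi_1]$, and at $\xi_1$
\[
\alpha^0-\alpha^+=\theta+o(1),\qquad Z^0-Z^-=\tfrac{\sqrt\pi}2\,\beta\,e^{3\pi i/4-i\xi_1}+o(\beta).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:gibbs} and \eqref{atxi1}, $\alpha^0(0)+\ell(\xi)\le-\frac13\beta^{1/10}$ on $[0,\xi_1]$. As long as $\alpha^0\le-\frac14\beta^{1/10}$, the term $e^\alpha$ in \eqref{volt} contributes $o(1)$ to both $Z^0$ and $\alpha^0$. So this bound holds on all of $[0,\xi_1]$. We conclude by \eqref{atxi1} and the expansion
\[
\int_0^\xi t^{1/2}e^{it}dt=\tfrac{\sqrt\pi}2e^{3\pi i/4}-i\xi^{1/2}e^{i\xi}+O(\xi^{-1/2}).\qedhere
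\]
\end{proof}

\section{The self-similar profile}
\begin{proof}[Proof of Theorem \ref{th:profile}]
The solutions $(\alpha^0,Z^0)$ and $(\alpha^+,Z^+)$ coincide exactly when $\alpha^0=\alpha^+$ and $\mathcal M=1$ at $\xi_1$, where
\[
\mathcal M(\delta,\beta,\theta):=\frac{Z^+-Z^-}{Z^0-Z^-}\Big|_{\xi=\xi_1}.
\]
By Proposition \ref{pr:left} and Lemma \ref{le:inner}, there is $C_0\ge1$ such that, whenever $0<|F|\le\beta^{1/10}$,
\begin{equation}\label{M}
C_0^{-1}|F|\le|\mathcal M|\le C_0|F|,\qquad\arg\mathcal M=\arg F+\Theta\beta+O(\beta^{9/10}).
\end{equation}

\emph{Step 1: choice of a box.} By Proposition \ref{pr:nonzero}, there are arbitrarily large $\beta_0$ such that $|\mathcal R(\delta_1,\beta_0)|\gtrsim1$ at $\delta_1=(\eps_1\beta_0)^{-2/3}$. Let $\delta_2=\beta_0^{-1/10}$. The rectangle $[\delta_1,\delta_2]\times[\beta_0,2\beta_0]$ consists of admissible parameters.

Since $\nu>1$, the value $|F(\delta_1,\beta_0)|$ is large. On the other hand, \eqref{Rsmooth} and $\nu<\frac52$ give
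\[
|F|\lesssim\beta^{-1/2}\delta^{-\nu-1/2}\lesssim\beta_0^{-1/5}\qquad\text{for }\delta_2/e\le\delta\le\delta_2.
\]
Hence there is a largest $\delta_*\in(\delta_1,\delta_2/e)$ with $\max_\beta|F(\delta_*,\beta)|=4C_0$. Let the maximum be attained at $\beta_*$.

On $[\delta_*,\delta_2]\times[\beta_0,2\beta_0]$ we have $|F|\le4C_0$. By \eqref{Rsmooth}, the derivatives of $F$ of any order $N$ in $(\log\delta,\log\beta)$ are at most $C_N\beta_0^{3/2}$. Inequality \eqref{LK} with $N=150$ therefore gives, on this rectangle,
\begin{equation}\label{gradF}
|\nabla_{\log\delta,\log\beta}F|\lesssim\beta_0^{1/100}.
\end{equation}

Let $\delta^*>\delta_*$ be the first value with $|F(\delta^*,\beta_*)|=1/(4C_0)$. Let $\mathcal I\subset[\beta_0,2\beta_0]$ be an interval of length $\beta_0^{19/20}$ containing $\beta_*$, and set
\[
\mathcal B=[\delta_*,\delta^*]\times\mathcal I\times[-1,1].
\]
By \eqref{gradF}, $F(\delta,\beta)=F(\delta,\beta_*)+o(1)$ on $\mathcal B$. Hence $|F|\gtrsim1$ on $\mathcal B$, and a continuous determination of $\arg F$ has oscillation $O(\beta_0^{1/100}\log\beta_0)$ there.

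By \eqref{M}, $|\mathcal M|>1$ on the face $\delta=\delta_*$ and $|\mathcal M|<1$ on the face $\delta=\delta^*$. The term $\Theta\beta$ increases by $\Theta\beta_0^{19/20}$ across $\mathcal I$, which dominates all the errors. So there is an integer $n$ such that $\arg\mathcal M-2\pi n$ is negative on one $\beta$-face and positive on the other. By Lemma \ref{le:inner}, $\alpha^0-\alpha^+$ has the sign of $\theta$ on the faces $\theta=\pm1$. Thus
\begin{equation}\label{map}
\big(\log|\mathcal M|,\ \arg\mathcal M-2\pi n,\ (\alpha^0-\alpha^+)(\xi_1)\big)
\end{equation}
satisfies the Poincar\'e-Miranda conditions on $\mathcal B$, with strict inequalities. We now fix $\beta_0$ and $\mathcal B$, and allow the constants to depend on them.

\emph{Step 2: the solution at infinity for $a>0$.} Write $\chi=-(1+i\beta)/\xi+\zeta$ and $\zeta^*(\xi)=\overline{\zeta(\bar\xi)}$. For $c>0$, we look for solutions to \eqref{ode} with
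\[
e^\alpha=\frac c\xi\exp\Big(-\frac12\int_\xi^\infty(\zeta+\zeta^*)\Big).
\]
The equation becomes
\[
\zeta_\xi+i\zeta=\mathcal H(\zeta):=\frac{e^\alpha}\xi-\frac{1+i\beta}{\xi^2}-\frac{3\chi}{2\xi}-a\chi^2.
\]
On a narrow sector $|\arg(\xi-\xi_2)|\le\vartheta'$ we solve
\begin{equation}\label{inf}
\zeta(\xi)=-\int_\xi^{\xi+e^{i\vartheta'}\infty}e^{i(\xi'-\xi)}\mathcal H(\zeta)(\xi')\,d\xi'.
\end{equation}
On the set of holomorphic $\zeta$ with $|\zeta|\le|\xi|^{-3/2}$, we have $\mathcal H=O(|\xi|^{-2})$, and the Lipschitz constant of $\mathcal H$ in the corresponding norm is $O(1/\xi_2)$. The kernel decays exponentially. So for large $\xi_2$ there is a unique solution. It is $O(|\xi|^{-2})$, and it depends continuously on $a\in[0,1]$ and on $(c,\beta)$ in compact sets.

For $a=0$, the solution $(\alpha^+,Z^+)$ belongs to this family. Indeed, by \eqref{close}, \eqref{sys}, \eqref{subst} and Cauchy's estimates, it satisfies $e^\alpha=O(1/|\xi|)$ and $\chi=O(1/|\xi|)$ in a sector. So it satisfies \eqref{inf}, and then $\zeta=O(|\xi|^{-2})$. The constant $c=\lim\xi e^{\alpha^+}$ is continuous in $(\delta,\beta)$, since the limit is uniform.

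\emph{Step 3: conclusion.} For small $a>0$, let $(\alpha^+,Z^+)$ now denote the solution of Step 2 with this same $c$. Let $(\alpha^0,Z^0)$ solve \eqref{volt} with the same value at the origin as before, and keep $Z^-$ unchanged. By continuous dependence, both solutions extend up to $\xi_1$, and the resulting map \eqref{map} converges uniformly on $\mathcal B$ as $a\to0$. It therefore has a zero for every small $a$.

This zero gives a solution to \eqref{ode} on $[0,\infty)$, regular at the origin. Set $\psi=\alpha(0)+\int_0^\xi\chi$ and $Q=a^ae^{a\psi}$. Then $Q$ solves \eqref{profile} and does not vanish, so it is smooth by elliptic regularity. In the sector $\chi=-(1+i\beta)/\xi+O(|\xi|^{-2})$, and Cauchy's estimates give the bounds on $\nabla^lQ$. Finally $\gamma|Q|^{\gamma-1}=(1+a)e^\alpha$ is bounded uniformly for small $a$.
\end{proof}

\section{Finite time blow-up}
If $u$ is radial and $A=0$, then $J$ is a gradient and $\mathbb PJ=0$. By the uniqueness result of \cite{AMS} recalled in the Introduction, it suffices to find a radial solution to
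\begin{equation}\label{SP}
i\partial_tu=-\Delta u+\phi u+f(u),\qquad f(u)=|u|^{\gamma-1}u,
\end{equation}
that satisfies \eqref{asym}. For \eqref{NLS} one omits $\phi$ in what follows.

Fix an integer $k\ge2C_*+4$, let $\gamma_0=\max\{\gamma_1,k+4\}$, and fix $\gamma\ge\gamma_0$. Constants may now depend on $\gamma$. The non-linearity in \eqref{SP} is locally Lipschitz on $H^k$. Hence \eqref{SP} is locally well posed in $H^k$, the charge is conserved, and solutions persist as long as their $H^k$ norm is bounded.

Let $\tau=T-t=e^{-s}$, $y=x/\sqrt\tau$ and $u=\tau^{-a(1+i\beta)}U(s,y)$. Then
\begin{gather*}
\partial_sU=\mathcal L_0U-if(U)-i\Phi U,\\
\mathcal L_0=i\Delta-\tfrac12y\cdot\nabla-a(1+i\beta),\qquad\Phi=\tau^{2-2a}(-\Delta)^{-1}|U|^2.
\end{gather*}
The perturbation $v=U-Q$ solves
\begin{equation}\label{veq}
\partial_sv=\mathcal Lv+\mathcal N,\qquad\mathcal L=\mathcal L_0+\mathcal V,\qquad\mathcal Vv=-if'(Q)v,
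\end{equation}
where $i\mathcal N=f(Q+v)-f(Q)-f'(Q)v+\Phi U$.

We work in the real Hilbert space $\mathcal Y$ of radial functions in $\dot H^q\cap\dot H^k$, with $q=\frac32-\frac{7a}4$. We have $Q\in\mathcal Y$, and $H^k_{\rm rad}\subset\mathcal Y\subset L^{12/(7a)}\cap L^\infty$.

\begin{lemma}\label{le:lin}
The operator $\mathcal L$ satisfies the hypothesis of Lemma \ref{le:qc} on $\mathcal Y$. If $\|v\|_{\mathcal Y}\le1$, $\|u\|_{L^2}\le1$ and $s\ge0$, then
\begin{equation}\label{N}
\|\mathcal N\|_{\mathcal Y}\lesssim\|v\|_{\mathcal Y}^2+e^{-s/4}.
\end{equation}
\end{lemma}

\begin{proof}
The semigroup of $\mathcal L_0$ is
\[
e^{s\mathcal L_0}v=e^{-a(1+i\beta)s}\big(e^{i(1-e^{-s})\Delta}v\big)(e^{-s/2}\,\cdot\,).
\]
It multiplies the $\dot H^l$ norm by $e^{-(a+l/2-3/4)s}$. The decay rate is $a/8$ for $l=q$, and at least $C_*+1$ for $l=k$.

Pointwise, $|\mathcal Vv|\le C_*|v|$. The coefficients of $\mathcal V$ and all their derivatives are $O(\langle y\rangle^{-2})$. Every $v\in\mathcal Y$ is the sum of a function in $H^k$ and a function with bounded derivatives of all orders. Hence $\mathcal V$ is bounded on $\mathcal Y$, and by Rellich's theorem the map
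\[
\mathcal Kv=(\mathcal Vv,[\nabla^k,\mathcal V]v)
\]
is compact from $\mathcal Y$ to $\dot H^q\times L^2$. On the domain of $\mathcal L$ we obtain
\[
\langle\mathcal Lv,v\rangle_{\mathcal Y}\le-\frac a8\|v\|_{\mathcal Y}^2+\|\mathcal Kv\|\,\|v\|_{\mathcal Y}\le-\frac a{16}\|v\|_{\mathcal Y}^2+\frac4a\|\mathcal Kv\|^2.
\]
So $\mathcal L-\frac4a\mathcal K^*\mathcal K$ generates an exponentially decaying semigroup.

We estimate $\mathcal N$ in $H^k$. Since $\gamma\ge8$, we have $2(\gamma-2)\ge12/(7a)$. So $f''(Q+\theta v)$ is bounded in $L^2$ for $\theta\in[0,1]$, and it is bounded in $\dot H^k$ by the Moser estimate. By Taylor's formula, the first three terms of $i\mathcal N$ sum to $O(\|v\|_{\mathcal Y}^2)$ in $H^k$.

Next, $\|U\|_{L^2}\le\tau^{a-3/4}$ and $\|U\|_{\mathcal Y}\lesssim1$. Hence
\[
\|\Phi\|_{L^\infty}\lesssim\tau^{2-2a}\|U\|_{L^2}^{4/3}\|U\|_{L^\infty}^{2/3}\lesssim\tau^{1-2a/3},\qquad\|\Phi\|_{\dot H^k}\lesssim\tau^{2-2a}\|U\|_{H^k}\lesssim\tau.
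\]
It follows that $\|\Phi U\|_{H^k}\lesssim\tau^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Pi$ and $\kappa$ be given by Lemma \ref{le:qc}. We may assume $2\kappa\le a/8$. Choose a Euclidean norm $|\cdot|$ on the range of $\Pi$ for which $\langle\mathcal Lp,p\rangle\ge-\frac\kappa2|p|^2$. By density, there is a real space $\mathcal F$ of radial $C_c^\infty$ functions that $\Pi$ maps isomorphically onto its range.

Let $\varphi\in C_c^\infty(\R^3)$ be radial and equal to $1$ near the origin. Take $r_0$ small, then $s_0$ large, and set $T=e^{-s_0}$. For $p$ in the ball $B=\{|p|\le e^{-\kappa s_0}\}$ of the range of $\Pi$, we prescribe
\[
U(s_0,y)=\varphi(\sqrt T\,y/r_0)\,Q(y)+g(y),
\]
where $g\in\mathcal F$ is chosen so that $\Pi v(s_0)=p$. A dyadic decomposition shows that the cut-off changes $Q$ by $O((\sqrt T/r_0)^{a/4})$ in $\mathcal Y$. Hence $\|v(s_0)\|_{\mathcal Y}\lesssim e^{-\kappa s_0}$.

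The corresponding datum $u_0$ is radial, smooth and supported in $\{|x|\lesssim r_0\}$. It satisfies $|\nabla^lu_0|\lesssim|x|^{-2a-l}$ for $l=0,1$. So its charge and energy are $O(r_0^{1-4a})$, which is arbitrarily small.

Suppose that $|\Pi v(s)|\le e^{-\kappa s}$ on $[s_0,s_1]$. Duhamel's formula for $(1-\Pi)v$, Lemma \ref{le:qc}, estimate \eqref{N} and a continuity argument give
\begin{equation}\label{boot}
\|v(s)\|_{\mathcal Y}\le Ce^{-\kappa s}\qquad\text{on }[s_0,s_1],
\end{equation}
with $C$ independent of $s_0$ and $s_1$. Together with the conservation of charge, this bounds the $H^k$ norm on $[s_0,s_1]$. So the solution persists as long as $|\Pi v|\le e^{-\kappa s}$.

Assume that for every $p\in B$ there is a first time $s_*(p)\ge s_0$ at which $|\Pi v|=e^{-\kappa s}$. At that time \eqref{veq}, \eqref{N} and \eqref{boot} yield
\[
\frac d{ds}\big(e^{\kappa s}|\Pi v|\big)\ge\frac\kappa2-Ce^{-\kappa s}>0.
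\]
Hence $s_*$ is continuous in $p$. The map $p\mapsto e^{\kappa(s_*-s_0)}\Pi v(s_*)$ is then a retraction of $B$ onto its boundary, which contradicts Brouwer's theorem.

Therefore \eqref{boot} holds for all $s\ge s_0$, for some $p\in B$. This is \eqref{asym}. Since $Q(0)\neq0$, the $L^\infty$ norm of $u$, and with it the $H^2$ norm, tends to infinity as $t\uparrow T$. If $\gamma$ is an odd integer, the non-linearity is a polynomial in $u,\bar u$, and all Sobolev norms of $u$ remain finite on $[0,T)$.
\end{proof}

\section{Blow-up in other gauges}
The density $|u|^2$ is unchanged by the gauge transformations $(u,\phi,A)\mapsto(e^{i\theta}u,\phi-\partial_t\theta,A+\nabla\theta)$. For the solutions of Theorem \ref{th:main}, its value at the origin is comparable to $(T-t)^{-2/(\gamma-1)}$. The singularity is therefore not an effect of the Coulomb gauge, and it cannot be removed by passing to the Lorenz gauge or to any other.

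\end{document}
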